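\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}

\title{The Erd\H{o}s similarity conjecture beyond exponential decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that some set of positive Lebesgue measure contains no affine copy of $\{1/n!\}$. More generally, the Erd\H{o}s similarity conjecture holds for every lacunary null sequence with $\log(1/a_n)\leq n\exp((\log n)^{\alpha})$, $\alpha<1/2$, and for every set containing arbitrarily long geometric progressions of ratio at most $1/2$, however quickly the ratios tend to $0$. The proof rests on a random covering of the interval of dilations by Bohr sets, and also gives a short new proof of the conjecture for geometric sequences.
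\end{abstract}

\section{Introduction}

An \emph{affine copy} of a set $A\subseteq\R$ is a set $x+tA$ with $x\in\R$ and $t\neq0$, and $A$ is called \emph{universal} if every measurable set of positive Lebesgue measure contains an affine copy of it. Finite sets are universal, by the density theorem. Erd\H{o}s conjectured in 1974 that no infinite set is \cite{Erdos}. Since universality passes to subsets and affine copies, and unbounded sets are not universal, the problem reduces to sequences $a_n\searrow0$.

The known cases require either additive structure or slow decay. Of the first kind is Bourgain's theorem that a sum of three infinite sets is not universal \cite{Bourgain87}, which has recently been extended to certain sums of two sets \cite{Sumsets,MY}. Of the second kind is the theorem of Falconer and Eigen on sequences with $a_{n+1}/a_n\to1$ \cite{Falconer,Eigen}, and the more flexible spacing criterion of Kolountzakis and Chleb\'{\i}k \cite{Kolountzakis,Chlebik}; see \cite{Svetic,JLM} for surveys. None of these applies to \emph{lacunary} sequences, that is, those with $\limsup a_{n+1}/a_n<1$, and even $\{2^{-n}\}$ was open until 2026, when OpenAI proved the conjecture for geometric sequences \cite{OpenAI} (see also the exposition of Iosevich and Yavicoli \cite{IY}). Jiang and Xi then extended this to all null sequences with $\inf a_{n+1}/a_n>0$ \cite{JX}.

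Our subject is sequences that decay faster than any exponential. Kulkarni and Mora Cu\'ellar \cite{KM} point to $\{1/n!\}$ and $\{e^{-n^2}\}$ as examples left untouched by these results. For such sequences one could avoid all copies apart from a small exceptional set of parameters \cite{Kolountzakis,KM}, but we know of no earlier proof of non-universality for a sequence with $a_{n+1}/a_n\to0$. We settle the first of the two examples. In fact we use no arithmetic information about the set, only the number of scales that it occupies.

Let $N_A(J)$ be the number of $j\in\{1,\ldots,J\}$ such that $A$ meets $(2^{-j},2^{-j+1}]$, and write
\[
\Lambda(n)=\sqrt{\frac{\log n}{\log\log n}}.
\]

\begin{thm}\label{thm:scales}
Let $A\subseteq\R$, and suppose that
\[
N_A(J)\geq J\exp\big(-o(\Lambda(J))\big)
\]
along some sequence $J\to\infty$. Then $A$ is not universal: for every $\varepsilon>0$ there is a compact set $E\subseteq[0,1]$ of measure greater than $1-\varepsilon$ that contains no affine copy of $A$. In particular, this holds for $A=\{1/n!\,:\,n\geq1\}$.
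\end{thm}

The sequences treated in \cite{OpenAI,JX} have $N_A(J)\geq cJ$ for large $J$, so those results are included. The theorem also applies to $\{n^{-n}\}$, to $\{2^{-p}:p\text{ prime}\}$, to $\{\exp(-n(\log n)^{c})\}$ for every $c>0$, and in general to every lacunary null sequence with $\log(1/a_n)\leq n\exp((\log n)^{\alpha})$ for some $\alpha<1/2$.

When ratios repeat, no restriction on the rate of decay is needed.

\begin{thm}\label{thm:progressions}
Suppose that for every $n$ the set $A\subseteq\R$ contains an affine copy of $\{\lambda_n,\lambda_n^2,\ldots,\lambda_n^n\}$ for some $0<\lambda_n\leq1/2$. Then the conclusion of Theorem \ref{thm:scales} holds for $A$.
\end{thm}

Under essentially this hypothesis, Mooroogen and Yavicoli \cite{MY} showed that $A+A$ and $A-A$ are not universal. Theorem \ref{thm:progressions} implies their statement, since both sets contain a translate of $A$. It also shows that there are non-universal sequences for which $a_{n+1}/a_n\to0$ faster than any prescribed rate, and that $\{2^{-\lfloor n^{\gamma}\rfloor}\}$ is not universal for $1<\gamma<2$.

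The full conjecture remains open, and our method does not reach $\{e^{-n^2}\}$.

Both theorems follow from an estimate for finite sets. The \emph{density} of a periodic set is the proportion of a period that it occupies.

\begin{thm}\label{thm:finite}
There is an absolute constant $C$ with the following property. Let $n\geq16$ and $g\geq1$, and let $F=\{a_1,\ldots,a_n\}$ satisfy $0<a_{j+1}\leq a_j/2$ and $a_1/a_n\leq2^{gn}$. Then there is a periodic Borel set of density at most
\[
C\cdot\frac{\log g+\log\log n}{\Lambda(n)}
\]
that meets $x+tF$ for all $x\in\R$ and $t\in[1,2]$. If $F$ is a geometric progression, the term $\log g$ can be omitted.
\end{thm}

To describe the proof, consider the simplest candidate for such a set, $W=\{y:\|\xi y\|\leq\varepsilon\}$, where $\|\cdot\|$ is the distance to the nearest integer. For $S\subseteq F$, it meets $x+tS$ for all $x$ as soon as $\xi tS$ is $\varepsilon$-dense modulo $1$. If $S$ is a sufficiently lacunary set of $k$ points and $\xi$ is large, then the set $T$ of dilations for which this fails has measure exponentially small in $k$, but it is not empty. One would like to catch these dilations using a further point $b\in F$, much larger than the points of $S$, by adding $x+bT$ to $W$. This cannot be done directly, because as $x$ varies the sets $x+bT$ sweep out the whole line.

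Our remedy is to let $\xi$ depend on the leading digits of $x$. Let $z$ be the first point to the right of $x$ in a fixed grid of mesh about $b$, and define $\tau$ by $x+\tau b=z$. There is a Bohr set $B$, determined by the ratios of the points of $S$, such that after a suitable correction to $\xi$, the points $x+tb$ with $t\in T\cap(\tau+B)$ lie in a set which depends only on $z$. Thus all dilations in $\tau+B$ are dealt with at a cost that is an exponentially small fraction of the measure of $B$. The correction hardly affects points much smaller than those of $S$. We can therefore repeat the step with many pairs $(S,b)$, working inward from the two ends of $F$, and pay for $W$ only once. For random $x$ the resulting translates of Bohr sets are essentially independent, and they cover $[1,2]$ once their total measure is of order $gk^2$. Hence $k$ need only be large compared with $\log g$. Each Bohr set has measure at least $k^{-O(k^2)}$, and this is the origin of the function $\Lambda$.

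The argument is self-contained, but several of its ingredients have appeared before. Bourgain \cite{Bourgain87} used preimages of subsets of tori and counted the phases attached to quotients of points; Mooroogen and Yavicoli \cite{MY} observed that for geometric progressions this count does not depend on the ratio. Taking a union bound over a net of dilations, and then discarding the exceptional base points, goes back to Kolountzakis \cite{Kolountzakis}. Yip \cite{Yip}, in solving the analogous problem for unbounded sets, used one point of the pattern to detect that the others have all missed their targets. In that setting the location of a point reveals which term of the pattern it is, which is not so here. Finally, the construction in \cite{OpenAI} also shares a single allowance of measure among many scales, by the different means of routing points through a random tree. The new element is the sequence of frequency corrections and the covering that it produces.

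Section \ref{sec:hitting} reduces the problem to dilations in $[1,2]$, and Section \ref{sec:bohr} introduces the corrections and their Bohr sets. The main construction occupies Section \ref{sec:construction}. We deduce Theorem \ref{thm:finite} in Section \ref{sec:finite}, and the remaining statements in Section \ref{sec:final}.

\section{Hitting sets}\label{sec:hitting}

We write $|E|$ for the Lebesgue measure of $E\subseteq\R$, and $\T=\R/\Z$. Logarithms are natural unless a base is indicated.

\begin{defn}
A \emph{hitting set} for a non-empty set $A\subseteq\R$ is a periodic Borel set that meets $x+tA$ for all $x\in\R$ and $t\in[1,2]$. Let $\beta(A)\in[0,1]$ be the infimum of the densities of hitting sets for $A$.
\end{defn}

This is a periodic version of a quantity studied by Chleb\'{\i}k \cite{Chlebik}. We need three standard properties.

\begin{enumerate}
\item (Monotonicity): If $\emptyset\neq F\subseteq A$ then $\beta(A)\leq\beta(F)$.

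\item (Affine invariance): $\beta(\lambda A+c)=\beta(A)$ for $\lambda\neq0$ and $c\in\R$. Indeed, $U$ is a hitting set for $A$ if and only if $\lambda U$ is one for $\lambda A+c$.

\item (Non-universality): If $\beta(A)=0$, then for every $\varepsilon>0$ there is a compact $E\subseteq[0,1]$ with $|E|>1-\varepsilon$ that contains no affine copy of $A$.

To see this, list the numbers $\pm2^j$, $j\in\Z$, as $\lambda_1,\lambda_2,\ldots$, and let $U_m$ be a hitting set for $\lambda_mA$ of density less than $2^{-m}\varepsilon$. Translates of $U_m$ are also hitting sets, and the average of $|(U_m+c)\cap[0,1]|$ as $c$ runs over a period is the density of $U_m$. So we may assume that $|U_m\cap[0,1]|<2^{-m}\varepsilon$. Every affine copy of $A$ has the form $x+t\lambda_mA$ with $t\in[1,2]$, and hence meets $\bigcup U_m$. We take for $E$ a large enough compact subset of $[0,1]\setminus\bigcup U_m$.
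\end{enumerate}

\section{Corrections and Bohr sets}\label{sec:bohr}

Fix an integer $k\geq32$. A finite set $S\subseteq(0,\infty)$ is \emph{$K$-lacunary} if $a/a'\geq K$ for all $a>a'$ in $S$. A \emph{block} is an $8k$-lacunary set with exactly $k$ elements.

\begin{defn}
The set of \emph{corrections} of a block $S$ is
\[
\Xi_S=\Big\{\sum_{a\in S}\frac{s_a}{ka}\ :\ s_a\in\{0,1,\ldots,2k\}\Big\}.
\]
For $v\in\R$ and $r>0$ let
\[
d_S(v)=\max_{a,a'\in S}\Big\|\frac{av}{ka'}\Big\|,
\qquad
B_S(r)=\big\{v\in[-\tfrac12,\tfrac12]\,:\,d_S(v)\leq r\big\}.
\]
\end{defn}

The function $d_S$ is even and subadditive, and the following bounds are immediate from the definitions (for the second, take $a=a'$):
\begin{align}
d_S(v)&\leq|v|\cdot\max S/\min S &&\text{for all }v,\label{eq:upper}\\
|v|&\leq k\,d_S(v)&&\text{if }|v|\leq k/2,\label{eq:lower}\\
\|\zeta av\|&\leq2k^2d_S(v)&&\text{for }\zeta\in\Xi_S,\ a\in S,\label{eq:stable}\\
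0\leq\zeta&\leq\textstyle\sum_{a\in S}2/a&&\text{for }\zeta\in\Xi_S.\label{eq:size}
\end{align}
By \eqref{eq:stable}, when $v$ lies in a small Bohr set, all the phases $\zeta av$ are close to $0$, whichever correction $\zeta$ is used. At a dilation of order $1$, on the other hand, the phases can be prescribed.

\begin{prop}\label{prop:tuning}
Let $S$ be a block, $\tau\in[\frac12,3]$ and $(u_a)_{a\in S}\in\T^S$. Then there is a $\zeta\in\Xi_S$ such that $\|\zeta a\tau-u_a\|\leq3/k$ for all $a\in S$.
\end{prop}

\begin{proof}
For $\zeta=\sum_{a'} s_{a'}/(ka')$ and $a\in S$ we have
\[
\zeta a\tau=\sum_{a'<a}\frac{s_{a'}a\tau}{ka'}+\frac{s_a\tau}{k}+\sum_{a'>a}\frac{s_{a'}a\tau}{ka'}.
\]
Choose the $s_a$ in increasing order of $a$, so that when we come to $s_a$ the first sum is already determined. The numbers $s\tau/k$, $0\leq s\leq2k$, form a progression with step $\tau/k$ and total length $2\tau\geq1$. We can therefore choose $s_a$ so that the first two terms add up to within $\tau/2k$ of $u_a$, modulo $1$. Whatever the later choices are, the last sum is non-negative and at most $2\tau\sum_{j\geq1}(8k)^{-j}\leq\tau/2k$. The total error is at most $\tau/k\leq3/k$.
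\end{proof}

We shall need to enlarge a Bohr set slightly without much increasing its measure. The next statement is a simple form of Bourgain's selection of a regular radius \cite{Bourgain99}.

\begin{prop}\label{prop:radius}
For every block $S$ there is an $r$ with $k^{-4}\leq r\leq2k^{-4}-k^{-7}$ and
\[
k^{-5k^2}\leq|B_S(r+k^{-7})|\leq2\,|B_S(r)|.
\]
\end{prop}

\begin{proof}
Partition $\T^{S\times S}$ into $k^{4k^2}$ cubes of side $k^{-4}$, and consider the map
\begin{equation}\label{eq:map}
v\mapsto\Big(\frac{av}{ka'}\bmod1\Big)_{a,a'\in S}.
\end{equation}
Some cube has a preimage $P$ in $[0,\frac12]$ with $|P|\geq\frac12k^{-4k^2}$. For $v_0\in P$ we have $P-v_0\subseteq B_S(k^{-4})$. Since $k\geq32$, this gives
\[
|B_S(k^{-4})|\geq k^{-5k^2}\geq2^{-k^3}.
\]
The lower bound in the statement thus holds for all $r$ in the given range. If the upper bound failed for each of the radii $r=k^{-4}+jk^{-7}$, $0\leq j<k^3$, we would get $|B_S(2k^{-4})|>1$, which is impossible.
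\end{proof}

\section{The construction}\label{sec:construction}

\begin{prop}\label{prop:main}
Let $k\geq32$, $H\geq\log k$ and $L\geq32Hk^{5k^2}$. Suppose that $F\subseteq(0,\infty)$ contains blocks $S_1,\ldots,S_L$ and points $b_1,\ldots,b_{L+1}$ with the following properties, where $S_*=\bigcup S_i$ and $R=\max S_*/\min S_*$.
\begin{enumerate}
\item[(a)] $S_*$ is $8k$-lacunary, and $\max S_i<\min S_{i+1}$ for $1\leq i<L$.
\item[(b)] $b_{i+1}\leq R^{-2}b_i$ for $1\leq i\leq L$, and $b_{L+1}\geq\max S_*$.
\item[(c)] There is a set $\mathcal{T}\subseteq[1,2]$ with at most $e^H$ elements such that for every $t\in[1,2]$, some $t'\in\mathcal{T}$ satisfies $d_{S_i}(t-t')\leq k^{-8}$ for all $i$.
\end{enumerate}
Then
\[
\beta(F)\leq120\cdot\frac{\log(kH)}{k}.
\]
\end{prop}

The proof takes up the rest of this section.

\medskip
\textbf{Parameters}: Let $Q=\lfloor k/\log(k^2H)\rfloor$. If $Q=0$ the asserted bound exceeds $1$, so we may assume that $Q\geq1$. Then
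\begin{equation}\label{eq:Q}
\frac1k\leq\frac1Q\leq\frac{4\log(kH)}{k}.
\end{equation}
Call a $k$-tuple of points of $\T$ \emph{spread} if each of the arcs $[j/Q,(j+1)/Q)$, $0\leq j<Q$, contains one of them. A uniformly random $k$-tuple fails to be spread with probability at most
\begin{equation}\label{eq:spread}
Q(1-1/Q)^k\leq ke^{-k/Q}\leq\frac1{kH}.
\end{equation}

Write $d_i=d_{S_i}$, let $r_i$ be the radius given by Proposition \ref{prop:radius} for $S_i$, and set
\[
B_i^-=B_{S_i}(r_i),\qquad B_i=B_{S_i}(r_i+k^{-7}).
\]
Then $k^{-5k^2}\leq|B_i|\leq1$. Conditions (a)--(c) persist if we decrease $L$ and keep only the initial blocks and points, so in place of the lower bound on $L$ we may assume that
\begin{equation}\label{eq:total}
32H\leq\sum_{i=1}^L|B_i|\leq33H.
\end{equation}
Note also that $R\geq(8k)^{k-1}\geq32k^8$.

\medskip
\textbf{Partitions}: For $1\leq i\leq L+1$ let $p_i$ be the power of $2$ with $4b_i\leq p_i<8b_i$. Let $X=[0,p_1)$, with normalized Lebesgue measure $\mathbb{P}$, and let $\D_i$ be the partition of $X$ into intervals $[jp_i,(j+1)p_i)$. Then $\D_{i+1}$ refines $\D_i$. We shall construct a Borel set $U$ that meets $x+tF$ for all $x\in X$ and $t\in[1,2]$. Then $U+p_1\Z$ is a hitting set for $F$, and so
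\begin{equation}\label{eq:goal}
\beta(F)\leq|U|/p_1.
\end{equation}

Let $z_i(x)$ be the right endpoint of the interval of $\D_i$ containing $x$. For $1\leq i\leq L$ define
\[
\tau_i(x)=\frac{z_i(x)-x}{b_i},\qquad
\overline\tau_i(x)=\frac{z_i(x)-z_{i+1}(x)}{b_i}.
\]
The variable $\tau_i$ is uniformly distributed on $(0,p_i/b_i]$, an interval of length between $4$ and $8$. The variable $\overline\tau_i$ is constant on each interval of $\D_{i+1}$, and depends only on the position of that interval within its parent in $\D_i$. Hence $\overline\tau_1,\ldots,\overline\tau_L$ depend on disjoint sets of binary digits of $x$, and are independent. By (b) and \eqref{eq:upper},
\begin{equation}\label{eq:rounding}
|\tau_i-\overline\tau_i|\leq\frac{p_{i+1}}{b_i}\leq\frac8{R^{2}},
\qquad
d_i(\tau_i-\overline\tau_i)\leq\frac8R\leq k^{-8}.
\end{equation}

\medskip
\textbf{Covering the dilations}: Say that $x\in X$ is \emph{good} if for every $t'\in\mathcal{T}$ there is an $i\leq L$ with
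\begin{equation}\label{eq:good}
d_i\big(t'-\overline\tau_i(x)\big)\leq r_i+k^{-8},
\end{equation}
and \emph{bad} otherwise. This depends only on the interval of $\D_{L+1}$ containing $x$, so we apply the same terms to these intervals.

\begin{claim}\label{claim:cover}
The set of bad points has probability at most $1/k$. If $x$ is good, then $[1,2]\subseteq\bigcup_{i=1}^L(\tau_i(x)+B_i)$.
\end{claim}

\begin{proof}
Fix $t'\in\mathcal{T}$. By \eqref{eq:rounding}, the event \eqref{eq:good} occurs whenever $\tau_i(x)\in t'-B_i^-$. The latter set lies in $[\frac12,\frac52]$, so the event has probability at least $|B_i^-|/8\geq|B_i|/16$. For $i=1,\ldots,L$ these events are independent, so by \eqref{eq:total} the probability that none occurs is at most $\exp(-\frac1{16}\sum|B_i|)\leq e^{-2H}$. Summing over $t'\in\mathcal{T}$, the bad points have probability at most $e^{-H}\leq1/k$.

Now let $x$ be good and $t\in[1,2]$. Choose $t'$ as in (c), and then $i$ as in \eqref{eq:good}. Using \eqref{eq:rounding} again,
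\[
d_i\big(t-\tau_i(x)\big)\leq r_i+3k^{-8}\leq r_i+k^{-7}\leq2k^{-4}.
\]
Since $|t-\tau_i(x)|\leq8\leq k/2$, it follows from \eqref{eq:lower} that $|t-\tau_i(x)|\leq2k^{-3}\leq\frac12$. Thus $t-\tau_i(x)\in B_i$.
\end{proof}

\textbf{Choosing the frequency}: We define functions $\xi_0,\ldots,\xi_L:X\to\R$ inductively, so that $\xi_i$ is constant on the intervals of $\D_{i+1}$, and $\xi_i-\xi_{i-1}$ takes values in $\Xi_{S_i}$. Along the way we attach a small set $Z_I$ to each $I\in\D_i$, $i\leq L$. Start with $\xi_0=0$.

Suppose that $\xi_{i-1}$ has been defined. Let $I\in\D_i$, let $z$ be its right endpoint, and let $\xi$ be the value of $\xi_{i-1}$ on $I$. For $\omega\in\T^{S_i}$ consider the Borel set
\[
V_I(\omega)=\big\{v\in B_i\,:\,(\omega_a+\xi av)_{a\in S_i}\text{ is not spread}\big\}.
\]
If $\omega$ is uniformly distributed then so is the displayed tuple, for every fixed $v$. By \eqref{eq:spread} and Fubini's theorem there is therefore an $\omega^I$ for which $V_I=V_I(\omega^I)$ satisfies
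\begin{equation}\label{eq:V}
|V_I|\leq\frac{|B_i|}{kH}.
\end{equation}
Put
\[
Z_I=z+b_iV_I.
\]

Next, consider an interval $I'\in\D_{i+1}$ contained in $I$, and let $\overline\tau$ be the value of $\overline\tau_i$ on $I'$. If $\overline\tau\in[\frac12,3]$, let $\zeta\in\Xi_{S_i}$ be the correction given by Proposition \ref{prop:tuning} for the dilation $\overline\tau$ and the phases $u_a=\omega^I_a-\xi a\overline\tau$. Otherwise let $\zeta=0$. Set $\xi_i=\xi+\zeta$ on $I'$. This completes the inductive step, and ensures that
\begin{equation}\label{eq:tuned}
\big\|\xi_i(x)\,a\,\overline\tau_i(x)-\omega_a^I\big\|\leq\frac3k
\qquad\text{if }x\in I,\ a\in S_i\text{ and }\overline\tau_i(x)\in[\tfrac12,3].
\end{equation}
The correction varies with $I'$, but $Z_I$ does not. The next claim says that this one set nevertheless serves all $x\in I$, and continues to do so after the later corrections have been made.

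\begin{claim}\label{claim:dichotomy}
Let $i\leq L$, $x\in I\in\D_i$ and $t\in[1,2]\cap(\tau_i(x)+B_i)$. Then either $x+tb_i\in Z_I$, or every point of $\T$ is within $7/Q$ of one of the points $\xi_L(x)at\bmod1$, $a\in S_i$.
\end{claim}

\begin{proof}
We omit the argument $x$ from the notation. Let $v=t-\tau_i\in B_i$, so that $x+tb_i=z_i+b_iv$. If $v\in V_I$ then the first alternative holds. Assume that $v\notin V_I$, which means that $(\omega^I_a+\xi_{i-1}av)_{a\in S_i}$ is spread. Every point of $\T$ is then within $1/Q$ of an entry of this tuple. Since $6/k\leq6/Q$, it is enough to show that
\begin{equation}\label{eq:approx}
\big\|\xi_Lat-(\omega^I_a+\xi_{i-1}av)\big\|\leq\frac6k\qquad\text{for all }a\in S_i.
\end{equation}
Using $t=\tau_i+v$, the expression inside the norm is equal to
\[
(\xi_ia\overline\tau_i-\omega_a^I)\;+\;\xi_ia(\tau_i-\overline\tau_i)\;+\;(\xi_i-\xi_{i-1})av\;+\;(\xi_L-\xi_i)at.
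\]
We estimate the four terms in turn.

By \eqref{eq:lower} we have $|v|\leq2k^{-3}$, which together with \eqref{eq:rounding} gives $\overline\tau_i\in[\frac12,3]$. So by \eqref{eq:tuned} the first term has norm at most $3/k$.

By \eqref{eq:size} and (a), $0\leq\xi_ia\leq2\sum_{a'\in S_*}a/a'\leq4R$. So by \eqref{eq:rounding} the second term has absolute value at most $32/R\leq1/k$.

Since $\xi_i-\xi_{i-1}\in\Xi_{S_i}$ and $d_i(v)\leq2k^{-4}$, it follows from \eqref{eq:stable} that the third term has norm at most $4k^{-2}\leq1/k$.

Finally, $\xi_L-\xi_i$ is a sum of corrections of the blocks $S_{i+1},\ldots,S_L$, all of whose points are larger than $a$. By \eqref{eq:size} and (a),
\[
0\leq(\xi_L-\xi_i)at\leq4\sum_{a'\in S_*,\ a'>a}\frac a{a'}\leq\frac4{8k-1}\leq\frac1k.
\]
Adding the four bounds gives \eqref{eq:approx}.
\end{proof}

\textbf{The hitting set}: For $I\in\D_{L+1}$ let $I^+=I\cup(I+p_{L+1})$. By (b), if $x\in I$, $t\in[1,2]$ and $a\in S_*$, then $x+ta\in I^+$. If $I$ is bad, put $W_I=I^+$. If $I$ is good, let $\xi$ be the value of $\xi_L$ on $I$, and put
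\[
W_I=\big\{y\in I^+\,:\,\|\xi y-\varphi_I\|\leq7/Q\big\},
\]
where $\varphi_I\in\T$ is chosen so that $|W_I|\leq\frac{14}Q|I^+|$. This is possible because the inequality holds on average over $\varphi_I$. Define
\[
U=\bigcup_{i=1}^L\bigcup_{I\in\D_i}Z_I\ \cup\bigcup_{I\in\D_{L+1}}W_I.
\]

Let $x\in I\in\D_{L+1}$ and $t\in[1,2]$. If $x$ is bad, then $x+tS_*\subseteq W_I$. If $x$ is good, then by Claim \ref{claim:cover} we have $t\in\tau_i(x)+B_i$ for some $i$. By Claim \ref{claim:dichotomy}, either $x+tb_i\in U$, or there is an $a\in S_i$ such that $\xi_L(x)at$ is within $7/Q$ of $\varphi_I-\xi_L(x)x$ modulo $1$, and then $x+ta\in W_I$. In every case $U$ meets $x+tF$.

It remains to bound $|U|$. The partition $\D_i$ has $p_1/p_i\leq p_1/(4b_i)$ intervals, so by \eqref{eq:V} and \eqref{eq:total},
\[
\sum_{i=1}^L\sum_{I\in\D_i}|Z_I|\leq\frac{p_1}{4kH}\sum_{i=1}^L|B_i|\leq\frac{9p_1}k.
\]
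The sets $W_I$ with $I$ bad have total measure at most $2p_1/k$, by Claim \ref{claim:cover}, and those with $I$ good have total measure at most $28p_1/Q$. By \eqref{eq:goal} and \eqref{eq:Q},
\[
\beta(F)\leq\frac{11}k+\frac{28}Q\leq\frac{11+112\log(kH)}k\leq120\cdot\frac{\log(kH)}k.
\]
This proves Proposition \ref{prop:main}.\qed

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

It suffices to prove the stated bounds for $\beta(F)$. Let $k$ be the largest integer with $k^{11k^2}\leq n$. By enlarging $C$ we may assume that $n$ is large, and in particular that $k\geq32$. Since $\log n\asymp k^2\log k$, we have
\begin{equation}\label{eq:k}
k\asymp\Lambda(n),\qquad\log k\asymp\log\log n,
\end{equation}
with absolute implied constants.

By a \emph{run} we mean a set of consecutive terms of $a_1,\ldots,a_n$. Its \emph{span} is $\log_2$ of the ratio of its largest term to its smallest. From a run of $k^2$ terms we extract a block by keeping the terms in positions $k,2k,\ldots,k^2$. If this is done for several disjoint runs, then the indices of any two terms that are kept differ by at least $k$. Since $2^k\geq8k$, the blocks obtained, numbered from the smallest to the largest, satisfy condition (a) of Proposition \ref{prop:main}.

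\medskip
\textbf{The general case}: If $g>2^k$, the bound is trivial for large $C$, by \eqref{eq:k}. Rounding up, we may therefore assume that $g$ is an integer and $g\leq2^k$. Set
\[
H=9gk^2,\qquad L=32Hk^{5k^2},\qquad M=2k^2L.
\]
Then
\begin{equation}\label{eq:room}
32gML=64gk^2L^2\leq2^{23}g^3k^{10k^2+6}\leq k^{11k^2}\leq n.
\end{equation}

The terms $a_j$ with $j>n/2$ contain at least $\lfloor n/(2M)\rfloor\geq n/(4M)$ disjoint runs of $M$ terms. Their spans add up to at most $gn$, so one of them has span at most $4gM=8gk^2L$. Divide this run into $2L$ runs of $k^2$ terms. At least $L$ of these have span at most $8gk^2$, and from $L$ such runs we extract blocks $S_1,\ldots,S_L$ as above. They satisfy (a), and $R\leq2^{4gM}$.

Let $b_i=a_{8gMi}$ for $1\leq i\leq L+1$. By \eqref{eq:room} these indices are at most $n/2$, so $b_{L+1}\geq\max S_*$. Also $b_{i+1}/b_i\leq2^{-8gM}\leq R^{-2}$. This is (b).

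By \eqref{eq:upper}, $d_{S_i}(v)\leq2^{8gk^2}|v|$ for all $i$. So (c) holds with $\mathcal{T}=[1,2]\cap h\Z$, where $h=k^{-8}2^{-8gk^2}$; this set has $h^{-1}+1\leq e^H$ elements. Proposition \ref{prop:main} now gives
\[
\beta(F)\leq120\cdot\frac{\log(9gk^3)}k,
\]
which by \eqref{eq:k} is the required bound.

\medskip
\textbf{Geometric progressions}: Suppose that $a_{j+1}=\lambda a_j$ for all $j$, where $0<\lambda\leq1/2$. This time set
\[
H=k^3,\qquad L=32Hk^{5k^2},\qquad M=k^2L.
\]
Divide the last $M$ terms into $L$ runs of $k^2$ terms, and extract blocks $S_1,\ldots,S_L$ from them. Then (a) holds and $R\leq\lambda^{-M}$. Let $b_i=a_{2Mi}$ for $1\leq i\leq L+1$. There is room for these choices, because
\[
2M(L+1)+M\leq5ML=5120\,k^{10k^2+8}\leq n,
\]
and since $b_{i+1}/b_i=\lambda^{2M}\leq R^{-2}$, condition (b) holds.

The blocks are dilates of one another, so the functions $d_{S_i}$ all coincide. Partition $\T^{S_1\times S_1}$ into cubes of side $k^{-8}$, and for each cube that meets the image of $[1,2]$ under the map \eqref{eq:map}, choose one point of $[1,2]$ that is mapped into it. The resulting set $\mathcal{T}$ has at most $k^{8k^2}\leq e^H$ elements and satisfies (c). Hence
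\[
\beta(F)\leq480\cdot\frac{\log k}k,
\]
independently of $\lambda$. By \eqref{eq:k}, this completes the proof.\qed

\section{Proof of Theorems \ref{thm:scales} and \ref{thm:progressions}}\label{sec:final}

By Section \ref{sec:hitting}, in each case it is enough to find finite subsets $F\subseteq A$ with $\beta(F)\to0$.

\medskip
\textbf{Proof of Theorem \ref{thm:scales}}: Let $J$ belong to the given sequence. At least half of the indices $j$ counted by $N_A(J)$ have the same parity. For each of these choose a point of $A\cap(2^{-j},2^{-j+1}]$. This gives a set $F=\{a_1,\ldots,a_n\}\subseteq A$ with
\[
N_A(J)/2\leq n\leq J,\qquad0<a_{j+1}\leq a_j/2,\qquad a_1/a_n\leq2^J.
\]
Theorem \ref{thm:finite} applies with $g=J/n$, and by hypothesis $\log g=o(\Lambda(J))$. In particular $\log n\sim\log J$, so $\Lambda(n)\sim\Lambda(J)$. Since also $\log\log n=o(\Lambda(n))$, we conclude that $\beta(F)\to0$.

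For the examples, let $A=\{a_n\}$ be a lacunary null sequence with $\log(1/a_n)\leq n\exp((\log n)^\alpha)$ for large $n$, where $0<\alpha<1/2$. Each interval $(2^{-j},2^{-j+1}]$ contains a bounded number of terms. So for $J=\lfloor\log_2(1/a_n)\rfloor+1$ and large $n$ we have $J\geq N_A(J)\geq cn$, with $c>0$ independent of $n$, and
\[
\log\frac{J}{N_A(J)}\leq(\log n)^\alpha+O(1)=o(\Lambda(J)).
\]
Thus the hypothesis holds. This covers $a_n=1/n!$, because $\log n!\leq n\log n$.\qed

\medskip
\textbf{Proof of Theorem \ref{thm:progressions}}: By monotonicity, affine invariance and the last statement of Theorem \ref{thm:finite}, we have $\beta(A)\leq C\log\log n/\Lambda(n)$ for every $n\geq16$. Hence $\beta(A)=0$.\qed

\medskip
We close with the two consequences of Theorem \ref{thm:progressions} stated in the introduction. Given positive numbers $\rho_n$, concatenating geometric progressions of increasing length and sufficiently small ratio gives a non-universal sequence with $a_{n+1}/a_n\leq\rho_n$ for all $n$.

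For the second, let $f(u)=u^\gamma$ with $1<\gamma<2$, and fix $m\geq1$. Since $f'$ increases to $\infty$ and $f''\to0$, there are positive integers $n,d$ with $d\leq f'\leq d+1/(2m)$ on $[n,n+2m]$. For $0\leq j\leq2m$ the sequence $f(n+j)-dj$ is then non-decreasing and grows by at most $1$, so its integer part is constant for $m$ consecutive values of $j$. The corresponding terms $2^{-\lfloor(n+j)^\gamma\rfloor}$ form a geometric progression of length $m$ and ratio $2^{-d}$, and Theorem \ref{thm:progressions} applies.

\end{document}
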